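\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\noindent\textbf{Proof.}}{\hfill$\Box$\medskip}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Zp{\mathbb{Z}_p}
\def\Qp{\mathbb{Q}_p}
\def\g{\mathfrak{g}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
\def\fq{\mathfrak{q}}
\def\T{\ensuremath{\mathfrak{T}}}
\title{The degree of subgroup growth of\\ nilpotent and $p$-adic analytic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the degree of subgroup growth of every finitely generated
torsion-free nilpotent group, and of every compact $p$-adic analytic group,
up to an error of smaller order than the dimension. The main term solves an
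optimisation problem for weighted bases of the Lie algebra. For semisimple
groups, such as $\mathrm{SL}_n(\Zp)$, it is $3-2\sqrt2$ times the dimension.
For a fixed nilpotent group it is the exact limit of the normalised degrees
under direct powers and under base extension. The proof rests on the fact that
the subrings of a finite Lie ring cluster around few abelian sections.
\end{abstract}

\section{Introduction}

Grunewald, Segal and Smith~\cite{GSS} attached to a finitely generated
torsion-free nilpotent group $G$ (a \T-group) the series
$$\zeta_G(s)=\sum_{n\geq1}a_n(G)n^{-s}=\prod_p\zeta_{G,p}(s),$$
where $a_n(G)$ is the number of subgroups of index $n$. Its abscissa of
convergence
$$\alpha(G)=\limsup_{n\to\infty}\frac{\log(a_1(G)+\dots+a_n(G))}{\log n}$$
is the {\sl degree of subgroup growth} of $G$. We use the same notation for
compact $p$-adic analytic groups, counting open subgroups, and for Lie rings,
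counting subrings. The central result about this number is due to du~Sautoy
and Grunewald.

\begin{theorem}[\cite{duSG}]
Let $G$ be an infinite \T-group. Then $\alpha(G)$ is rational, and
$a_1(G)+\dots+a_n(G)\sim c\,n^{\alpha(G)}(\log n)^b$ for some $c>0$ and some
integer $b\geq0$.
\end{theorem}

The proof obtains $\alpha(G)$ from a resolution of singularities and does not
say how it depends on the structure of $G$. To find this dependence is one of
the basic problems of the subject; see the open problems in~\cite{LS}
and~\cite[Problem~4.5]{Vguide}. For groups of Hirsch length $h$ one has
$$(3-2\sqrt2)\,h-O(1)\leq\alpha(G)\leq h.$$
The upper bound is from~\cite{GSS}, and the lower bound is Klopsch's
(see~\cite[Chapter~5]{LS}). Sulca~\cite{Sulca} proved that $\alpha(G)$ depends
only on the complex Lie algebra of $G$. Among $p$-adic analytic groups,
dimension three is well understood~\cite{Ilani,KV}. As far as we know, even
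the leading term of $\alpha(\mathrm{SL}_n(\Zp))$ for $n\to\infty$ has not been
found.

Exact values have mostly come from explicit formulae for zeta functions.
In~\cite{V} Voll derived such formulae for the normal subgroups of many groups
of class two. He sorted lattices by their elementary divisors and their flags,
and found that the answer involves the points of a Pfaffian hypersurface.
Simple formulae cannot be expected in general: du~Sautoy and Lee~\cite{duSL}
have shown that the normal zeta function of a free nilpotent group need not be
uniform in $p$.

In this paper we keep the elementary divisors and the flags but do not attempt
to compute the zeta function. We show that they determine the leading term of
$\alpha(G)$ for every group.

\section{Statement of results}

Write $x_+=\max\{x,0\}$. For $\mu=(\mu_1,\dots,\mu_h)\in\mathbb{R}_{\geq0}^h$
and $s>0$ put
$$\Phi_s(\mu)=\int_0^\infty\big(\#\{i\mid\mu_i>t\}-s\big)_+^2\,dt.$$

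\begin{definition}
Let $\g$ be a Lie algebra of dimension $h$ over a field. A {\rm weighting} of
$\g$ is a basis $x_1,\dots,x_h$ together with real numbers $z_i,\mu_i\geq0$
such that
$$z_l+\mu_l\leq z_i+z_j\quad\text{whenever $x_l$ occurs in }[x_i,x_j].$$
We denote by $\sigma(\g)$ the infimum of the numbers $s>0$ for which every
weighting satisfies
\begin{equation}\label{adm}
\Phi_s(\mu)\leq4s\,(z_1+\dots+z_h).
\end{equation}
\end{definition}

Inequality~(\ref{adm}) always holds for $s=h$, and by continuity it holds for
$s=\sigma(\g)$. The weighting $z_i=\mu_i=1$ shows that
$(3-2\sqrt2)h\leq\sigma(\g)\leq h$. Our main result is the following.

\begin{theorem}\label{main}
For every $\varepsilon>0$ there is an $h_0$ with the following property. Let
$h\geq h_0$ and let $G$ be either
\begin{enumerate}
\item[(i)] a \T-group of Hirsch length $h$, or a Lie ring additively isomorphic
to $\Z^h$, with complex Lie algebra $\g$, or
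\item[(ii)] a compact $p$-adic analytic group of dimension $h$, or a $\Zp$-Lie
lattice of rank $h$, with $\Qp$-Lie algebra $\g$.
\end{enumerate}
Then
$$\sigma(\g)-1\leq\alpha(G)\leq\sigma(\g)+\varepsilon h.$$
\end{theorem}

Here $h_0$ depends neither on $G$ nor on $p$. Since $\sigma(\g)>h/6$, the ratio
$\alpha(G)/\sigma(\g)$ tends to $1$ uniformly as $h\to\infty$. The invariant
$\sigma$ can be evaluated in important cases.

\begin{proposition}\label{values}
Let $\g$ be a Lie algebra of dimension $h$ over $\C$ or $\Qp$.
\begin{enumerate}
\item[(a)] If $\g$ is semisimple, then $\sigma(\g)=(3-2\sqrt2)h$.
\item[(b)] For all $n\geq1$ we have $\sigma(\g^n)=n\,\sigma(\g)$.
\item[(c)] If $\g$ is free nilpotent of class two on $d\geq2$ generators, then
$$\sigma(\g)=\max\big\{d,\;h+d-\sqrt{d^2+2dh}\big\}.$$
\end{enumerate}
\end{proposition}

The next two results follow at once.

\begin{corollary}
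If $G$ is a compact $p$-adic analytic group with semisimple Lie algebra, then
$\alpha(G)=(3-2\sqrt2+o(1))\dim G$ as $\dim G\to\infty$. In particular,
uniformly in $p$,
$$\alpha(\mathrm{SL}_n(\Zp))\sim\alpha(\mathfrak{sl}_n(\Z))\sim(3-2\sqrt2)\,n^2.$$
\end{corollary}

For a \T-group $G$ and a number field $K$, let $G_K$ be any \T-group whose
rational Lie algebra is obtained from that of $G$ by extending scalars to $K$
and restricting them to $\Q$. Its complex Lie algebra is $\g^{[K:\Q]}$.

\begin{corollary}
For every infinite \T-group $G$ with complex Lie algebra $\g$,
$$\lim_{n\to\infty}\frac{\alpha(G^n)}{n}
=\lim_{[K:\Q]\to\infty}\frac{\alpha(G_K)}{[K:\Q]}=\sigma(\g).$$
\end{corollary}

For the Heisenberg group the limit is $2$. For the free class-two nilpotent
group on four generators it is the irrational number $14-4\sqrt6$.

Theorem~\ref{main} does not give the exact degree of an individual group, and
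our proof gives a very slow rate for the error term. An error of order
$\sqrt h$ is unavoidable in~(ii). To see this, let $h\geq3$ and give $\Zp^h$ the
bracket $[x,y]=\varphi(x)y-\varphi(y)x$, where $\varphi$ is a non-zero linear
form. Every sublattice is a subring, so $\alpha=h-1$. In a weighting, choose
$i$ with $\varphi(x_i)\neq0$. Then $\mu_j\leq z_i$ for all $j\neq i$, so
$\Phi_s(\mu)\leq(h-s)^2z_i$ for $s\geq1$. Hence $\sigma\leq h+2-2\sqrt{h+1}$.

An {\sl abelian section} of a Lie ring is a pair $(Z,A)$ of additive subgroups
with $[Z,Z]\subseteq A\subseteq Z$. Every additive subgroup between $A$ and $Z$
is then a subring; we say that it {\sl lies in} the section. This familiar
source of subrings gives the lower bound in Theorem~\ref{main}. The upper bound
holds because there is essentially no other source. Write $\ell(M)=\log_p|M|$
for a finite abelian $p$-group $M$. The {\sl distance} between subgroups
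$X,Y\leq M$ is $\ell(X/X\cap Y)+\ell(Y/X\cap Y)$.

\begin{theorem}\label{containers}
For every $\varepsilon>0$ there is an $h_1$ with the following property. Let
$h\geq h_1$ and $m\geq1$, let $p$ be a prime, and let $R$ be a Lie ring which is
additively generated by $h$ elements and satisfies $p^mR=0$. Then $R$ has a
family of at most $p^{\varepsilon h^2m}$ abelian sections such that every
subring of $R$ is at distance at most $\varepsilon hm$ from a subring lying in
one of them.
\end{theorem}

Several earlier ideas enter the proofs. Goldfeld, Lubotzky and Pyber~\cite{GLP}
counted congruence subgroups by means of abelian sections, and the number
$3-2\sqrt2$ appears in their work too. Sims~\cite{Sims} controlled the
commutators of a $p$-group by a few of its generators. Our greedy selections
follow the container method of Kleitman and Winston~\cite{KW}.
Lemmas~\ref{compress} and~\ref{many} adapt to abelian $p$-groups arguments in
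the spirit of Flanders~\cite{Flanders}, Neumann~\cite{Neumann} and
Amitsur~\cite{Amitsur}. Lemma~\ref{balanced} is an instance of the Kempf--Ness
criterion for semistability~\cite{KN}, and the passage to finite extensions in
Lemma~\ref{groups} is modelled on a result of Shalev~\cite{Shalev}.

Section~\ref{prelim} relates weightings to lattices and proves the lower bound.
Theorem~\ref{containers} is proved in Section~\ref{pfcont}, Theorem~\ref{main}
in Section~\ref{pfmain}, and Proposition~\ref{values} in
Section~\ref{pfvalues}.

\section{Weightings and lattices}\label{prelim}

Let $M$ be a module of finite length over a discrete valuation ring with
uniformiser $\pi$. We put
$$d_i(M)=\dim\pi^{i-1}M/\pi^iM,\qquad\Phi_s(M)=\sum_{i\geq1}(d_i(M)-s)_+^2.$$
If $M$ has elementary divisors $\pi^{\mu_1},\dots,\pi^{\mu_h}$, then
$\Phi_s(M)=\Phi_s(\mu)$. The {\sl rank} of $M$ is $d_1(M)$. It is subadditive
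in extensions and does not increase on passing to submodules or quotients.

Let $\nu_r(\mu)$ be the sum of the $r$ smallest entries of $\mu$. If
$\mu_1\geq\dots\geq\mu_h$, then
$\Phi_s(\mu)=\sum_r\big((r-s)_+^2-(r-1-s)_+^2\big)\mu_r$. The coefficients are
non-negative and non-decreasing in $r$. Therefore
\begin{equation}\label{nu}
\Phi_s(\mu)=\sum_{r=1}^hw_r\,\nu_r(\mu)\quad\text{with }w_r=w_r(s,h)\geq0.
\end{equation}

For a fixed basis, the permitted weights $(z,\mu)$ form a rational polyhedral
cone. By continuity and homogeneity it suffices to test~(\ref{adm}) on integral
weights. A weighting defines two filtrations,
$$F_t=\langle x_i\mid z_i\leq t\rangle,\qquad
F'_t=\langle x_i\mid z_i+\mu_i\leq t\rangle,$$
with $F'_t\subseteq F_t$ and $[F_t,F_u]\subseteq F'_{t+u}$. Conversely, every
such pair of filtrations with non-negative weights comes from a weighting,
because any two flags have a common adapted basis.

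Throughout, $L$ is a Lie ring which is free of rank $h$ either over $\Z$ (the
{\sl global case}) or over $\Zp$ (the {\sl local case}). Accordingly
$\g=L\otimes\C$ or $\g=L\otimes\Qp$, and $\sigma=\sigma(\g)$. We write
$L_p=L\otimes\Zp$ in the global case. In the local case $p$ is fixed and
$L_p=L$. For a sublattice $X\subseteq L_p$ of finite index we put
$e(X)=\ell(L_p/X)$.

The weights permitted by a basis depend only on which structure constants
vanish. In the global case, the Nullstellensatz shows that a vanishing pattern
which occurs over some field of characteristic zero occurs over a number field.
There are only finitely many patterns, so one number field realises them all.
Hence
\begin{equation}\label{fields}
\sigma(L\otimes k)\leq\sigma\quad\text{for all fields $k$ of characteristic zero,}
\end{equation}
with equality for $k=\Qp$ whenever $p$ splits completely in that number field.

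We use Birkhoff's formula (see~\cite{Butler}). Let $M$ be a finite abelian
$p$-group of rank at most $h$, let $d_i=d_i(M)$, and let $k_1\geq k_2\geq\dots$
be integers with $0\leq k_i\leq d_i$. The number $N(k)$ of subgroups $X$ with
$d_i(M/X)=k_i$ for all $i$ is
$\prod_ip^{k_{i+1}(d_i-k_i)}\binom{d_i-k_{i+1}}{k_i-k_{i+1}}_p$. At most $h$ of
the Gaussian coefficients differ from $1$, and so
\begin{equation}\label{birk}
p^{\sum k_i(d_i-k_i)}\leq N(k)\leq4^h\,p^{\sum k_i(d_i-k_i)}.
\end{equation}

\begin{lemma}\label{lower}
In the local case, $\alpha(L)\geq\sigma-1$.
\end{lemma}

\begin{proof}
We may assume that $\sigma>1$. Let $1<s<\sigma$, and choose an integral
weighting with $\Phi_s(\mu)>4s\sum z_i$. After multiplying the basis by a power
of $p$, we may assume that it lies in $L$ and has structure constants in $\Zp$.
For $n\geq1$ the lattices
$$Z=\bigoplus_i\Zp\,p^{nz_i}x_i,\qquad A=\bigoplus_i\Zp\,p^{n(z_i+\mu_i)}x_i$$
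form an abelian section. Put $d_i=d_i(Z/A)$ and $k_i=\lceil(d_i-s)_+/2\rceil$.
Then $k_i(d_i-k_i)\geq(s-1)k_i+\frac14(d_i-s)_+^2$. Let
$e=n\sum z_i+\sum k_i$. By~(\ref{birk}), the section contains at least
$$p^{(s-1)\sum k_i+n\Phi_s(\mu)/4}\geq p^{(s-1)e}$$
subrings of index $p^{e+c}$ in $L$, where $c$ is independent of $n$. Since
$\Phi_s(\mu)>0$, the number $e$ tends to infinity with $n$.
\end{proof}

Conversely, weightings control all abelian sections.

\begin{lemma}\label{special}
For all but finitely many pairs $(p,m)$ with $m\geq1$, every abelian section
$(Z,A)$ of $L_p$ with $p^mL_p\subseteq A$ satisfies
$$\Phi_\sigma(Z/A)\leq4\sigma\,e(Z)+m.$$
\end{lemma}

\begin{proof}
Suppose that there is a sequence of counterexamples with distinct pairs
$(p,m)$. For each of them choose bases $(x_i)$ and $(y_l)$ of $L_p$ such that
$Z=\bigoplus\Zp p^{z_i}x_i$ and $A=\bigoplus\Zp p^{a_l}y_l$. Then
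$0\leq z_i,a_l\leq m$. Write
$$y_l=\sum_ig_{il}x_i,\qquad[x_i,x_j]=\sum_lc_{ij}^l\,y_l.$$
Since $[Z,Z]\subseteq A\subseteq Z$, we have
\begin{equation}\label{vals}
v_p(g_{il})\geq z_i-a_l,\qquad v_p(c_{ij}^l)\geq a_l-z_i-z_j.
\end{equation}
Let $g_{IJ}$ denote the minors of $(g_{il})$, and put $z_I=\sum_{i\in I}z_i$
and $a_J=\sum_{l\in J}a_l$. If $\mu$ lists the exponents of the elementary
divisors of $Z/A$, then
\begin{equation}\label{minors}
\nu_r(\mu)=\min_{|I|=|J|=r}\big(v_p(g_{IJ})+a_J-z_I\big).
\end{equation}

Passing to a subsequence, we may assume that $z_i/m\to\bar z_i$ and
$a_l/m\to\bar a_l$, and that we are in one of two cases. In the first, $p$ is
constant, $m\to\infty$, and the two bases converge; we put $k=\Qp$. In the
second, $p\to\infty$; we let $k$ be a non-principal ultraproduct of the fields
$\mathbb{F}_p$, reduce the bases modulo $p$, and take all limits along the
ultrafilter. In both cases $k$ has characteristic zero, and we obtain bases
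$(\bar x_i)$ and $(\bar y_l)$ of $L\otimes k$. If one of the quantities
$c_{ij}^l$ or $g_{IJ}$ has non-zero image in $k$, then its valuation divided by
$m$ tends to zero.

Put $F_t=\langle\bar x_i\mid\bar z_i\leq t\rangle$ and
$F'_t=\langle\bar y_l\mid\bar a_l\leq t\rangle$. By~(\ref{vals}) we have
$F'_t\subseteq F_t$ and $[F_t,F_u]\subseteq F'_{t+u}$. So these filtrations
come from a weighting $(\bar z,\bar\mu)$ of $L\otimes k$. Consider the largest
$\nu$ such that the induced filtrations of the $r$-th exterior power satisfy
$(\wedge^rF')_t\subseteq(\wedge^rF)_{t-\nu}$ for all $t$. Computing it in a
common adapted basis, and again in the bases $(\bar x_i)$ and $(\bar y_l)$,
gives
$$\nu_r(\bar\mu)=\min\{\bar a_J-\bar z_I\mid|I|=|J|=r,\ \bar g_{IJ}\neq0\}.$$
By~(\ref{minors}), $\nu_r(\bar\mu)\geq\limsup\nu_r(\mu)/m$. Now~(\ref{nu})
yields $\Phi_\sigma(\bar\mu)\geq4\sigma\sum\bar z_i+1$. This contradicts the
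definition of $\sigma$, in view of~(\ref{fields}) in the global case.
\end{proof}

\begin{lemma}\label{section}
There is a constant $C_0=C_0(L)\geq1$ such that, for all $p$, $m\geq1$ and
$e\geq0$, an abelian section $(Z,A)$ of $L_p$ with $p^mL_p\subseteq A$ contains
at most $C_0\,p^{\sigma e+4hm}$ lattices $X$ with $e(X)\leq e$.
\end{lemma}

\begin{proof}
There are at most $(m+1)^h$ possibilities for the sequence $k_i=d_i(Z/X)$, and
$e(X)=e(Z)+\sum k_i$. For $k\geq0$ we have
$k(d-k)\leq\sigma k+\frac14(d-\sigma)_+^2$. Unless $(p,m)$ is exceptional in
Lemma~\ref{special}, the number of lattices is therefore at most
$(4(m+1))^hp^{\sigma e+m}$, by~(\ref{birk}). Note that $4(m+1)\leq p^{3m}$. The
exceptional pairs are absorbed in $C_0$.
\end{proof}

To pass from Lie lattices to groups we use the following facts
from~\cite[Chapters 3, 4, 8, 9]{DDMS}. A compact $p$-adic analytic group $G$ of
dimension $h$ has an open normal uniform subgroup $G_0$, which has rank $h$. As
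a set, $G_0$ may be identified with a Lie lattice $L$. Under this
identification powers become multiples, the Haar measures agree, and the open
uniform subgroups are the powerful Lie sublattices of finite index. Every open
subgroup of $G_0$ has an open normal uniform subgroup whose index is bounded in
terms of $p$ and $h$.

\begin{lemma}\label{groups}
In this situation, $\alpha(L)\leq\alpha(G)\leq\alpha(L)+1$.
\end{lemma}

\begin{proof}
If $X$ is a subring of finite index in $L$, then $p^2X$ is powerful, and hence
a subgroup. So $\alpha(L)\leq\alpha(G_0)\leq\alpha(G)$. Conversely, an open
subgroup $H\leq G_0$ has a normal uniform subgroup $V$ of index at most $p^c$,
where $c$ is a constant. Then $H$ is a union of cosets of $V$ inside the set
$p^{-c}V\cap L$. This set contains at most $p^{ch}$ such cosets. So $V$
determines $H$ up to boundedly many choices, and $\alpha(G_0)=\alpha(L)$.

Now fix $H\leq G_0$ of index $p^a\leq n$, and a subgroup $F=G_1/G_0$ of
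$G/G_0$. The subgroups $K$ with $K\cap G_0=H$ and $KG_0=G_1$ correspond to
complements of $P=N_{G_0}(H)/H$ in $N_{G_1}(H)/H$. Since $G_0^{p^a}\leq H$, the
group $P$ has derived length $O(\log(a+2))$. Each derived factor $M$ has rank
at most $h$, so $|H^1(F,M)|\leq|F|^{h|F|}$. Descending the derived series, we
see that the complements fall into $n^{o(1)}$ classes under conjugation by $P$.
As $|P|\leq n$, there are at most $n^{1+o(1)}$ of them. Thus
$\alpha(G)\leq\alpha(G_0)+1$.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem~\ref{containers}}\label{pfcont}

Fix $0<\delta<1$ and put $\kappa=\lfloor\delta m\rfloor$, so that
$\kappa+1>\delta m$. We allow $\kappa=0$. In this subsection all additive groups
are finite and killed by $p^m$, and characters take values in $\Qp/\Zp$.
{\sl Implied constants depend only on $\delta$}, and on $K$ in
Lemma~\ref{compress}.

We use four elementary facts.
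\begin{itemize}
\item A group of rank $r$ has length $\ell\leq rm$.
\item If $\ell(M)\leq Km$, then $p^\kappa M$ has rank at most $K/\delta$.
\item Let $E$ be a square matrix over $\Qp$. Its columns generate a subgroup of
order at least $|\det E|_p$ in $(\Qp/\Zp)^n$. This follows from the theory of
elementary divisors.
\item In a group of rank at most $h$, there are at most $p^{3hD}$ subgroups
within distance $D$ of a given one. Indeed, each is reached by descending and
then ascending in steps of index $p$, with fewer than $p^h$ choices at each
step.
\end{itemize}

\subsubsection{Two lemmas on biadditive maps}

\begin{lemma}\label{compress}
Let $T:U\times V\to W$ be biadditive, with $\ell(T(u,V))\leq Km$ for all
$u\in U$.
\begin{enumerate}
\item[(a)] There are $u_1,\dots,u_n\in U$, with $n\leq K/\delta$, such that
$p^\kappa T(U,V_n)\subseteq W_n$, where
$$V_n=\bigcap_{i\leq n}\ker T(u_i,\cdot),\qquad W_n=\sum_{i\leq n}T(u_i,V).$$
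\item[(b)] If also $\ell(T(U,v))\leq Km$ for all $v\in V$, then
$p^{2\kappa}T(U,V)$ generates a group of length $O(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Start with $V_0=V$ and $W_0=0$. As long as
$p^\kappa T(U,V_{n-1})\not\subseteq W_{n-1}$, choose $u_n\in U$,
$v_n\in V_{n-1}$ and a character $\xi_n$ of $W$ which vanishes on $W_{n-1}$,
such that $\xi_nT(u_n,v_n)$ has order greater than $p^\kappa$. We must bound
the number $n$ of steps.

We have $\xi_jT(u_i,v_k)=0$ if $j>i$ or $k>i$. Lift the matrix
$(\xi_jT(u_i,v_k))_{j,k\leq n}$ to a matrix $E_i$ over $\Qp$, lifting zeros to
zero. Then $E_i$ is supported in its upper left $i\times i$ block, and its
$(i,i)$ entry has absolute value at least $p^{\kappa+1}$.

For $c_1,\dots,c_n\in\{0,1\}$, let $\Delta_l$ be the principal minor of
$\sum c_iE_i$ on the indices $l,\dots,n$, and let $\Delta_{n+1}=1$. The minor
$\Delta_l$ depends only on $c_l,\dots,c_n$. Its two values for $c_l=0$ and
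$c_l=1$ differ by $(E_l)_{ll}\Delta_{l+1}$. So we may choose $c_n,\dots,c_1$ in
turn such that $|\Delta_l|_p\geq p^{\kappa+1}|\Delta_{l+1}|_p$ for all $l$. For
$u=\sum c_iu_i$ this gives $(\kappa+1)n\leq\ell(T(u,V))\leq Km$.

(b) The groups $V/V_n$ and $W_n$ have length $O(m)$. Hence
$p^\kappa V\subseteq V_n+\langle v'_1,\dots,v'_r\rangle$ for some $r=O(1)$, and
$p^{2\kappa}T(U,V)\subseteq W_n+\sum_jT(U,v'_j)$.
\end{proof}

\begin{lemma}\label{many}
Let $T:V\times V\to W$ be biadditive and let $q\geq1$. Then one of the
following holds.
\begin{enumerate}
\item[(a)] There are $x_1,\dots,x_q,y_1,\dots,y_q\in V$ such that the elements
$T(x_c,y_k)$ generate a group of length at least $q^2(\kappa+1)$.
\item[(b)] There is a subgroup $U\leq V$ such that $V/U$ has rank at most $q^4$
and $p^\kappa T(x,V)$ has rank less than $3q^3$ for all $x\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (b) fails. For $a=1,\dots,q$ in turn we construct an element $x_a$,
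elements $y^a_1,\dots,y^a_q\in V$, and characters $\xi^a_1,\dots,\xi^a_q$ of
$W$.

The conditions $\xi^i_jT(x,y^b_k)=0$, for $i,b<a$ and all $j,k$, define a
subgroup of $V$ whose quotient has rank at most $q^4$. So this subgroup
contains an element $x_a$ for which $p^\kappa T(x_a,V)$ has rank at least
$3q^3$. Put
\begin{align*}
V'&=\{y\in V\mid\xi^i_jT(x_c,y)=0\text{ for all }i<a,\ c\leq a,\ j\leq q\},\\
W'&=\langle T(x_c,y^b_k)\mid c\leq a,\ b<a,\ k\leq q\rangle.
\end{align*}
Both $V/V'$ and $W'$ have rank at most $q^3$. Hence the image of $T(x_a,V')$ in
$W/W'$ has at least $q$ cyclic direct summands of order greater than
$p^\kappa$. We can therefore choose $y^a_k\in V'$ and characters $\xi^a_j$
vanishing on $W'$ such that the matrix $(\xi^a_jT(x_a,y^a_k))_{j,k}$ is
diagonal, with diagonal entries of order greater than $p^\kappa$.

We claim that $\xi^i_jT(x_c,y^b_k)=0$ unless $i=b\geq c$. If $c>\max\{i,b\}$,
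this holds by the choice of $x_c$. Otherwise it holds by the choice of $y^b_k$
if $b>i$, and by the choice of $\xi^i_j$ if $i>b$.

Put $y_k=\sum_by^b_k$. Consider the matrix $(\xi^i_jT(x_c,y_k))$, with rows
indexed by $(i,j)$ and columns by $(c,k)$. It is block triangular, and its
diagonal blocks are the diagonal matrices just constructed. So it has a lift
whose determinant has absolute value at least $p^{q^2(\kappa+1)}$. This
gives~(a).
\end{proof}

\subsubsection{An ideal with abelian quotient}

Let $\Lambda$ be a subring of $R$. We construct subrings
$I\subseteq\Lambda'\subseteq\Lambda$ such that
\begin{equation}\label{stage1}
[\Lambda',\Lambda']\subseteq I,\qquad\ell(\Lambda/\Lambda')\leq2\delta hm+O(m),
\end{equation}
and such that $I$ belongs to a list of at most $p^{7\delta h^2m+O(hm)}$
subrings. The list will not depend on $\Lambda$.

Put $q=\lceil2/\delta^2\rceil$ and $K_0=2q/\delta$. Start with the subring
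$S=0$. Suppose that some $2q$ elements of $\Lambda$ generate, together with
$S$, a subring $S^*$ with $\ell(S^*/S)\geq K_0m$. Then replace $S$ by $S^*$,
and repeat for as long as possible. Since $\ell(R)\leq hm$, at most $\delta h$
elements are adjoined altogether. So there are at most $p^{\delta h^2m}$
possibilities for the final subring $S$.

For $x\in\Lambda$ put
$$\beta(x)=\ell\big(([x,\Lambda]+S)/S\big).$$
Then $\beta(x+y)\leq\beta(x)+\beta(y)$, and $\beta(nx)\leq\beta(x)$ for
$n\in\Z$. By the choice of $S$, we have $\ell(([y,S]+S)/S)\leq K_0m$ for all
$y\in\Lambda$. The Jacobi identity gives
$[[x,y],\Lambda]\subseteq[x,\Lambda]+[y,[x,\Lambda]]$. Hence
\begin{equation}\label{jacobi}
\beta([x,y])\leq2\beta(x)+K_0m\qquad(x,y\in\Lambda).
\end{equation}

Apply Lemma~\ref{many} to the bracket $\Lambda\times\Lambda\to\Lambda/S$.
Alternative~(a) is excluded by the choice of $S$, since
$q^2(\kappa+1)>K_0m$. Let $U$ be the subgroup provided by~(b), and put
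$U_1=p^\kappa U$. Then $\beta\leq3q^3m$ on $U_1$, and $p^\kappa\Lambda/U_1$ has
rank at most $q^4$. Define subgroups of the subring $p^\kappa\Lambda$ by
$$U_{n+1}=U_n+[U_n,U_n].$$
The $p$-group $U_{n+1}/U_1$ has rank at most $q^4$. Any generating set of it
therefore contains a generating set of size at most $q^4$. So it is generated
by at most $q^4$ elements, each of which lies in $U_n$ or is a bracket of two
elements of $U_n$. With $\beta_n=\max_{U_n}\beta$, we deduce
from~(\ref{jacobi}) that
$$\beta_{n+1}\leq3q^3m+q^4(2\beta_n+K_0m).$$

Since $\ell(p^\kappa\Lambda/U_1)\leq q^4m$, there is an $n\leq q^4/\delta+1$
with $\ell(U_{n+1}/U_n)\leq\kappa$. For this $n$ we have
$p^\kappa U_{n+1}\subseteq U_n$ and $\beta_n=O(m)$. Put $\Lambda'=p^\kappa U_n$.
This is a subring, because
$$[\Lambda',\Lambda']\subseteq p^{2\kappa}U_{n+1}\subseteq\Lambda'.$$
Moreover $\ell(\Lambda/\Lambda')\leq2\kappa h+q^4m$. Lemma~\ref{compress}(b),
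applied to the bracket $U_n\times U_n\to\Lambda/S$, shows that
$$\ell\big(([\Lambda',\Lambda']+S)/S\big)=O(m).$$
Finally put $I=[\Lambda',\Lambda']+(S\cap\Lambda')$. Then~(\ref{stage1}) holds,
and the distance from $I$ to $S$ is at most $2\delta hm+O(m)$. Counting the
choices of $S$ and the subgroups near each gives the stated bound for the list.

\subsubsection{Abelian subrings}

Fix $I$ in the list. Let $\fq$ be the quotient by $I$ of the normaliser of $I$
in $R$. Then $\fa=\Lambda'/I$ is an abelian subring of $\fq$. We construct an
abelian section of $\fq$ which contains a subring close to $\fa$.

Start with $\fc=\fq$. If some $x\in\fa$ has $\ell([x,\fc])\geq m/\delta$,
replace $\fc$ by the centraliser of $x$ in $\fc$, and repeat. Each step lowers
$\ell(\fc)$ by at least $m/\delta$, so there are at most $\delta h$ steps. The
final subring $\fc$ contains $\fa$, and $\ell([x,\fc])\leq m/\delta$ for all
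$x\in\fa$.

Apply Lemma~\ref{compress}(a) to the bracket $\fa\times\fc\to\fc$. It provides
$u_1,\dots,u_n\in\fa$, with $n\leq\delta^{-2}$, such that
$$p^\kappa[\fa,\fc_1]\subseteq B:=\sum_i[u_i,\fc].$$
Here $\fc_1$ is the centraliser of $u_1,\dots,u_n$ in $\fc$; it contains $\fa$.
We have $\ell(B)=O(m)$, so $p^\kappa B$ has rank $O(1)$. If
$b=\sum[u_i,c_i]\in B$, then
$$[b,\fc]\subseteq\sum_i\big([u_i,\fc]+[c_i,[u_i,\fc]]\big),$$
and this group has length $O(m)$. Consequently the centraliser $\fc_2$ of
$p^\kappa B$ in $\fc_1$ satisfies $\ell(\fc_1/\fc_2)=O(m)$. Put
$$A=p^\kappa B\cap\fc_2,\qquad Z=\{z\in\fc_2\mid[z,\fc_2]\subseteq A\}.$$
The group $A$ is central in the subring $\fc_2$, so $(Z,A)$ is an abelian
section of $\fq$. Furthermore $p^{2\kappa}\fa\cap\fc_2\subseteq Z$. Thus
$(p^{2\kappa}\fa\cap\fc_2)+A$ lies in this section, and its distance from $\fa$
is at most $2\kappa h+O(m)$.

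The section is determined by $I$ and the two sequences of elements chosen
above. We may pad these sequences with zeros to the lengths
$\lfloor\delta h\rfloor$ and $\lfloor\delta^{-2}\rfloor$. So for each $I$ there
are at most $p^{\delta h^2m+O(hm)}$ possible sections.

Taking preimages in $R$, we obtain at most $p^{8\delta h^2m+O(hm)}$ abelian
sections. Every subring of $R$ is within distance $4\delta hm+O(m)$ of a
subring lying in one of them. Theorem~\ref{containers} follows on taking
$\delta\leq\varepsilon/9$ and $h$ large. \hfill$\Box$

\subsection{Proof of Theorem~\ref{main}}\label{pfmain}

Fix $0<\theta\leq1/2$. We assume that $h$ is large in terms of $\theta$ alone.

\subsubsection{Subrings of bounded depth}

Let $s_p(m,e)$ be the number of subrings $X$ of $L_p$ with $p^mL_p\subseteq X$
and $e(X)\leq e$. Apply Theorem~\ref{containers} to $R=L_p/p^mL_p$ with
$\varepsilon=\theta^4/6$. Each $X$ is within distance $\varepsilon hm$ of a
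lattice $X^*$ lying in one of $p^{\varepsilon h^2m}$ sections, and
$e(X^*)\leq e+\varepsilon hm$. Each $X^*$ serves at most
$p^{3\varepsilon h^2m}$ subrings $X$. By Lemma~\ref{section}, and since
$\sigma\leq h$,
\begin{equation}\label{depth}
s_p(m,e)\leq C_0\,p^{\sigma e+5\varepsilon h^2m+4hm}
\leq C_0\,p^{\sigma e+\theta^4h^2m}.
\end{equation}

\subsubsection{Subrings of arbitrary type}

The bound~(\ref{depth}) is weak when $e$ is small compared with $hm$, that is,
when $L_p/X$ has only a few large elementary divisors. We deal with these by
intersecting several subrings.

Fix $e\geq1$ and a partition $\rho_1\geq\rho_2\geq\dots$ of $e$, and put
$e_j=\rho_1+\dots+\rho_j$. We count the subrings $\Lambda$ with
$d_i(L_p/\Lambda)=\rho_i$ for all $i$. To do so we choose the subrings
$\Lambda_j=\Lambda+p^jL_p$, of index $p^{e_j}$, successively for $j$ in the
sequence $0,1,2,4,8,\dots$. Let $m$ be the last term of this sequence with
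$e_m>\theta^2hm$, and put $m=0$ if there is none. By~(\ref{depth}), the number
of choices for $\Lambda_m$ is at most
\begin{equation}\label{thick}
C_0\,p^{\sigma e_m+\theta^2he}.
\end{equation}

Now let $j<j'$ be consecutive terms with $j\geq m$ and $\rho:=\rho_{j+1}>0$.
Put $b=e_{j'}-e_j$. By the choice of $m$,
$$e_j\leq e_{j'}\leq\theta^2hj',\qquad
\rho\leq\frac{e_{j'}}{j+1}\leq2\theta^2h\leq\theta h.$$
Fix $\Lambda_j$, and let $\mathcal G$ be the set of possible $\Lambda_{j'}$. For
$X\in\mathcal G$, the group $\Lambda_j/X$ has order $p^b$ and rank $\rho$. Put
$k=\lfloor\theta h/\rho\rfloor$, so that $k\geq\theta h/(2\rho)$.

The intersection $Y$ of $k$ members of $\mathcal G$ is a subring containing
$p^{j'}L_p$, and $e(Y)\leq e_j+kb$. The group $\Lambda_j/Y$ has rank at most
$k\rho$, so it has at most $p^{k\rho b}$ subgroups of index $p^b$. Counting
$k$-tuples by their intersections, we obtain
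$$|\mathcal G|^k\leq s_p(j',e_j+kb)\,p^{k^2\rho b}.$$
Insert~(\ref{depth}) and take $k$-th roots. Since
$\sigma e_j+\theta^4h^2j'\leq2\theta^2h^2j'$, the result is
\begin{equation}\label{thin}
|\mathcal G|\leq C_0\,p^{\sigma b+\theta hb+4\theta h\rho j'}.
\end{equation}

For $j=0$ we have $\rho j'=\rho_1\leq e$. For $j\geq1$ we have
$\rho j'\leq4(e_j-e_{\lfloor j/2\rfloor})$. So the numbers $\rho j'$ add up to
at most $5e$. There are at most $\log_2e+2$ steps with $\rho>0$, and at most
$2^e$ partitions of $e$. Multiplying~(\ref{thick}) by the bounds~(\ref{thin})
gives
\begin{equation}\label{final}
a_{p^e}(L_p)\leq2^e\,C_0^{\log_2e+3}\,p^{(\sigma+22\theta h)e}
\leq C_1\,p^{(\sigma+22\theta h+2)e}.
\end{equation}
The constant $C_1$ depends on $L$, but not on $p$ or $e$.

\subsubsection{Conclusion}

In the local case, Lemma~\ref{lower} and~(\ref{final}) give
$$\sigma-1\leq\alpha(L)\leq\sigma+22\theta h+2.$$
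Together with Lemma~\ref{groups}, and with $\theta$ chosen small, this proves
part~(ii).

For part~(i), let $G$ be a \T-group and let $L$ be a full Lie lattice in its
rational Lie algebra. Then $\zeta_{G,p}=\zeta_{L,p}$ for almost all
$p$~\cite[Theorem~4.1]{GSS}. For every $p$, the factor $\zeta_{G,p}$ counts the
open subgroups of the pro-$p$ completion of $G$. This is a $p$-adic analytic
group with Lie algebra $L\otimes\Qp$. At a prime for which equality holds
in~(\ref{fields}), the lower bound in part~(ii) gives $\alpha(G)\geq\sigma-1$.

For the upper bound we use~(\ref{final}) at almost all primes. At the remaining
primes we use the local case, Lemma~\ref{groups} and~(\ref{fields}). We find a
constant $C_2$ such that
$$a_{p^e}(G)\leq C_2\,p^{(\sigma+22\theta h+4)e}\quad\text{for all $p$ and $e$.}$$
The function $a_n(G)$ is multiplicative, so
$a_n(G)\leq n^{\sigma+22\theta h+4+o(1)}$. Hence
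$\alpha(G)\leq\sigma+22\theta h+5$. The same argument applies to Lie rings over
$\Z$. As $\theta$ was arbitrary, the theorem follows. \hfill$\Box$

\subsection{Proof of Proposition~\ref{values}}\label{pfvalues}

A weighting over $\Qp$ gives one over $\C$ by means of an embedding
$\Qp\to\C$. So in the upper bounds for (a) and~(c) we may work over $\C$.

\begin{lemma}\label{balanced}
Let $V$ and $W$ be Hermitian spaces, and let $T:V\times V\to W$ be a non-zero
alternating bilinear map. Suppose that the Hilbert--Schmidt norms of
$T(u,\cdot)$ and of $\langle T(\cdot,\cdot),w\rangle$ are constant for unit
vectors $u\in V$ and $w\in W$, respectively. Let $F$ and $F'$ be filtrations of
$V$ and $W$, with weights $z_i$ and $a_l$, such that
$T(F_t,F_u)\subseteq F'_{t+u}$. Then
$$\frac1{\dim W}\sum a_l\leq\frac2{\dim V}\sum z_i.$$
\end{lemma}

\begin{proof}
Choose orthonormal bases $(u_i)$ and $(w_l)$ adapted to $F$ and $F'$. Consider
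the probability distribution on triples $(i,j,l)$ proportional to
$|\langle T(u_i,u_j),w_l\rangle|^2$. Its three marginals are uniform, and
$a_l\leq z_i+z_j$ on its support. Now take expectations.
\end{proof}

\noindent(a) Let $\tau$ be the conjugation with respect to a compact real form
of $\g$, and put $\langle x,y\rangle=-\mathrm{Kill}(x,\tau y)$. Then
$(\mathrm{ad}\,x)^*=-\mathrm{ad}\,\tau x$. So $\mathrm{ad}\,x$ has
Hilbert--Schmidt norm $\|x\|$. For an orthonormal basis $(u_i)$ we also have
$$\sum_{i,j}|\langle[u_i,u_j],w\rangle|^2=\sum_i\|[\tau u_i,w]\|^2=\|w\|^2.$$
Lemma~\ref{balanced} now shows that every weighting satisfies
$\sum\mu_i\leq\sum z_i$. The function $D\mapsto(D-s)_+^2/D$ is non-decreasing.
For $s\leq h$ it follows that
$$\Phi_s(\mu)\leq\frac{(h-s)^2}{h}\sum\mu_i\leq\frac{(h-s)^2}{h}\sum z_i.$$
For $s=(3-2\sqrt2)h$ we have $(h-s)^2=4sh$, so~(\ref{adm}) holds. The opposite
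inequality for $\sigma$ was noted after the definition.

\medskip
For (b) and (c) we encode an integral weighting of a Lie algebra $\mathfrak h$
over $k$ by the graded $k[t]$-lattices
$$Z=\bigoplus k[t]\,t^{z_i}x_i,\qquad A=\bigoplus k[t]\,t^{z_i+\mu_i}x_i$$
in $\mathfrak h[t]$. They form an abelian section. The colength of $Z$ is
$\sum z_i$, and $\Phi_s(Z/A)=\Phi_s(\mu)$. Every abelian section consisting of
graded lattices of finite colength arises in this way.

Suppose that a module $M$ of finite length over $k[t]_{(t)}$ has a filtration
with quotients $M_1,\dots,M_n$. The sum $d_1(M)+\dots+d_j(M)$ is the length of
$M/t^jM$. This length is subadditive in extensions, and additive for large $j$.
So the partition $(\sum_\nu d_i(M_\nu))_i$ dominates the partition
$(d_i(M))_i$. By convexity,
\begin{equation}\label{dom}
\Phi_s(M)\leq\sum_i\Big(\sum_\nu d_i(M_\nu)-s\Big)_+^2.
\end{equation}

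\noindent(b) Repeating a weighting of $\g$ in each summand shows that
$\sigma(\g^n)\geq n\sigma(\g)$. Conversely, let $(Z,A)$ encode an integral
weighting of $\g^n$. Intersect $Z$ and $A$ with the sum of the first $\nu$
copies of $\g[t]$, and project to the $\nu$-th copy. This gives a graded
abelian section $(Z_\nu,A_\nu)$ of $\g[t]$. The colengths of the $Z_\nu$ add up
to that of $Z$, and $Z/A$ has a filtration with quotients $Z_\nu/A_\nu$. Put
$s=\sigma(\g)$. By~(\ref{dom}) and the Cauchy--Schwarz inequality,
$$\Phi_{ns}(Z/A)\leq n\sum_\nu\Phi_s(Z_\nu/A_\nu)\leq4ns\sum z_i.$$

\noindent(c) Let $W=[\g,\g]$, $V=\g/W$ and $d'=\dim W=h-d$. The number in the
statement is the least $s\geq d$ with $(h-s)^2\leq2ds$. Give the $d$ generators
the weights $(z,\mu)=(1,n)$, and their commutators the weights $(0,2)$. Letting
$n\to\infty$ in~(\ref{adm}) shows that $\sigma$ satisfies both conditions.

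Conversely, let $s\leq h$ satisfy them, and let $(Z,A)$ encode an integral
weighting. Let $Z_V,A_V$ be the images of $Z,A$ in $V[t]$, and let $Z_W,A_W$ be
their intersections with $W[t]$. Then $[Z_V,Z_V]\subseteq A_W$. The map
$V\times V\to W=\wedge^2V$ satisfies the hypothesis of Lemma~\ref{balanced},
because the unitary group of $V$ acts irreducibly on $V$ and on $W$. So the
colength of $A_W$ in $W[t]$ is at most $(2d'/d)\sum z_i$.

The numbers $t_i=d_i(Z_W/A_W)$ therefore satisfy $t_i\leq d'$ and
$\sum t_i\leq(2d'/d)\sum z_i$. Also $d_i(Z_V/A_V)\leq d$. The function
$y\mapsto(d+y-s)_+^2$ is convex and vanishes at $0$. Hence~(\ref{dom}) gives
$$\Phi_s(Z/A)\leq\sum_i(d+t_i-s)_+^2\leq\frac{(h-s)^2}{d'}\sum t_i
\leq\frac{2(h-s)^2}{d}\sum z_i\leq4s\sum z_i.$$
This completes the proof. \hfill$\Box$

\end{document}
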